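\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{defn}{Definition}
\newtheorem{lem}{Lemma}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newcommand{\pr}{\noindent{\bf Proof}. }
\newcommand{\rem}{\noindent{\bf Remark}. }
\newcommand{\rems}{\noindent{\bf Remarks}. }
\newcommand{\E}{\mathbb{E}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\tr}{\mathrm{tr}\,}
\newcommand{\med}{\mathrm{med}}

\begin{document}

\title{Logarithmic roughness of the Bragg glass in $d=3$:\\ a lower bound at all positive temperatures}
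\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A three dimensional elastic medium in a random periodic potential is predicted to have mean square displacement of order $\log r$ at distance $r$. We prove the lower bound of this order for the discrete Gaussian model on a uniformly random substrate, at every positive temperature and uniformly in the volume. The bound also holds for the vortex-free random field XY model with a Villain field term of any strength.
\end{abstract}

\section{Introduction}

\subsection{overview}

We consider a scalar elastic medium on a three dimensional lattice, pinned by a random potential which is periodic in the displacement. This is the basic model for charge density waves and flux lattices with impurities. The question is how fast the mean square relative displacement $B(r)$ grows with the distance $r$.

Without disorder $B(r)$ is bounded. Larkin's perturbative calculation \cite{Lar70} gives $B(r)\sim r$, but it fails once the displacement is comparable to the period. The accepted prediction is $B(r)\sim\log r$, a behavior known as the Bragg glass. It is due to Villain and Fernandez \cite{VF84}, Nattermann \cite{Nat90}, Korshunov \cite{Kor93}, and Giamarchi and Le Doussal \cite{GL95}. It agrees with ground state simulations \cite{MMZ99}.

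The nearest rigorous work is by Dembin, Elboim, Hadas, and Peled \cite{DEHP24}. They record the prediction, and for ground states they prove localization in $d\ge5$ and upper bounds in lower dimensions, a power of the size in $d=3$. For a random force, which is linear in the displacement, see Dario, Harel, and Peled \cite{DHP21}. For $d=2$ at high temperature see Garban and Sep\'ulveda \cite{GS20}. We know of no earlier lower bound with a rate for the periodic model in $d=3$.

Here we prove the lower bound of the predicted order $\log r$ at every positive temperature (theorem \ref{final}). There is no small parameter. We do not treat the upper bound.

The method is to make Larkin's argument valid at a large scale. We add a mass $m$ and a white noise force whose variance is a small multiple of $m$. By a symmetry of the model the force amounts to a change of the substrate. Its energy density is of order $m$, far above the energy density $m^2$ at which the mass acts. Nevertheless we show that it hardly moves the Gibbs state. For this we fix the Fourier modes below a cutoff and lower the cutoff one dyadic scale at a time. The errors are summable, and a lower bound on the fluctuations at the scale $m^{-1}$ follows.

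Each step needs a convexity estimate which the Hamiltonian does not supply. It comes from the fact that the law of the field, averaged over the disorder, is log-concave. From this and a recent inequality of Chen and Klartag \cite{CK26} we deduce that its covariance is stable under any quadratic perturbation of small energy (lemma \ref{stab}).

Several other ingredients are borrowed. The symmetry is the statistical tilt symmetry of \cite{SVBO88}. The discrete Pr\'ekopa--Leindler inequality is from \cite{KL19}, \cite{HKS19}. The passage from noise stability to a variance bound is in the spirit of \cite{Cha14}. In section \ref{average} auxiliary fields are introduced by a Gaussian averaging transformation, as in Balaban's renormalization group (see \cite{Dim15}). They are integrated at increasing temperatures, as in the Parisi recursion (see \cite{Gue03}).

\subsection{the model}

Let $\La=(\bbZ/L\bbZ)^3$ and $N=L^3$. Fields carry the $\ell^2(\La)$ norm $\|\cdot\|$ and inner product $(\cdot,\cdot)$. For sites and momenta $|\cdot|$ is the sup norm. Let $J:\bbZ^3\to[0,\infty)$ be even, positive on the unit vectors, and such that $\sum_wJ(w)|w|^2<\infty$. The elastic form is
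\begin{equation}
(\phi,K\phi)=\frac12\sum_{x\in\La}\sum_{w\in\bbZ^3}J(w)\big(\phi(x+w)-\phi(x)\big)^2 .
\end{equation}
Its symbol $\hat K(p)$ is comparable to $|p|^2$ on $(-\pi,\pi]^3$. The main example is $K=-\Delta$.

The substrate $a$ is uniformly distributed on $[0,1)^\La$. Given $a$ and a temperature $0<T<\infty$, the field $\phi\in a+\bbZ^\La$ with $\phi(0)=a(0)$ has probability proportional to $\exp(-(\phi,K\phi)/2T)$. We write $\langle\cdot\rangle$ for thermal averages and $\E$ for the average over all randomness. Define
\begin{equation}
B(x)=\E\big(\phi(x)-\phi(0)\big)^2,\qquad \bar B(r)=(2r+1)^{-3}\sum_{|x|\le r}B(x).
\end{equation}
Our goal is the bound $\bar B(r)\ge c\log r$ for all integers $1\le r<L/2$, with $c>0$ independent of $r$ and $L$.

\subsection{the massive model}

Call an operator $A$ on $\bbR^\La$ \emph{admissible} if it is symmetric, positive definite, and commutes with translations. An example is $K+m^2$. For $a\in\bbR^\La$ put
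\begin{equation}
H_A(\phi)=\tfrac12(\phi,A\phi),\qquad F_A(a)=-T\log\sum_{\phi\in a+\bbZ^\La}e^{-H_A(\phi)/T}.
\end{equation}
Let $M_A(a)=\langle\phi\rangle$ be the mean in the corresponding Gibbs measure. Both $F_A$ and $M_A$ are $\bbZ^\La$-periodic. We write $\E_A$ for the combined thermal and substrate average. The covariance of $\phi$ under $\E_A$ commutes with translations. It is therefore diagonal in the real orthonormal Fourier basis, with eigenvalues $\sigma_A^2(p)=\sigma_A^2(-p)$.
\bigskip

\noindent\textbf{Convention}: The letters $C,c$ denote positive constants depending only on $T$ and $J$. Their values may differ between occurrences.

\section{Basic properties}

\subsection{shifts and convexity}

A force $f$ is equivalent to a shift of the substrate, since
\begin{equation}\label{shift}
H_A(\phi)-(f,\phi)=H_A(\phi-A^{-1}f)-\tfrac12(f,A^{-1}f).
\end{equation}
Differentiation gives $\nabla F_A=AM_A$ and $\nabla^2F_A=A-T^{-1}A\,\Cov_a(\phi)A$, where $\Cov_a$ is the thermal covariance. The Hessian of a periodic function has mean zero, so
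\begin{equation}\label{sumrule}
\E\,\Cov_a(\phi)=TA^{-1}.
\end{equation}
If $A\le C$ then $F_A$ is periodic in each variable with second derivative at most $C$. Its oscillation in each variable is then bounded, and the Efron--Stein inequality gives
\begin{equation}\label{varF}
\Var\,F_A\le CN .
\end{equation}
Since $d=3$, for $A=K+m^2$ with $mL\ge1$ we have
\begin{equation}\label{green}
A^{-1}(x,x)\le C .
\end{equation}

Under $\E_A$ the field has the density
\begin{equation}
e^{-(H_A(\phi)-F_A(\phi))/T}=\Big(\sum_{k\in\bbZ^\La}e^{-((k,A\phi)+H_A(k))/T}\Big)^{-1}
\end{equation}
on $\bbR^\La$. This density is even and log-concave.

Let $S(\phi|a)$ denote conditional Shannon entropy. For admissible $A,A'$ define the excess free energy of the $A'$-state in the $A$-model by
\begin{equation}
\cE(A',A)=\E_{A'}H_A-TS_{A'}(\phi|a)-\E F_A
=\E F_{A'}-\E F_A-\E_{A'}(H_{A'}-H_A).
\end{equation}
It is nonnegative by the Gibbs variational principle. Suppose $A'=A+\la P$, where $\la>0$ and $P$ is a projection on a set of Fourier modes. Then $\E F_{A'}$ is concave in $\la$ with derivative $\frac12\E_{A'}\|P\phi\|^2$. Hence
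\begin{equation}\label{concave}
\frac\la2\E_{A'}\|P\phi\|^2\le\E F_{A'}-\E F_A\le\frac\la2\E_A\|P\phi\|^2
\end{equation}
and
\begin{equation}\label{excess}
\cE(A',A)\le\frac\la2\Big(\E_A\|P\phi\|^2-\E_{A'}\|P\phi\|^2\Big).
\end{equation}

\subsection{midpoints}

For $\phi=b+k$ and $\phi'=b+k'$ in $b+\bbZ^\La$ define, sitewise,
\begin{equation}
\phi_-=b+\lfloor(k+k')/2\rfloor,\qquad \phi_+=b+\lceil(k+k')/2\rceil .
\end{equation}
The discrete Pr\'ekopa--Leindler inequality \cite[Theorem 1.2]{HKS19} says that for nonnegative functions on $b+\bbZ^\La$,
\begin{equation}\label{PL}
f_1(\phi)f_2(\phi')\le f_3(\phi_-)f_4(\phi_+)\ \text{ for all }\phi,\phi'
\quad\Longrightarrow\quad \sum f_1\sum f_2\le\sum f_3\sum f_4 .
\end{equation}
Put $h=\phi-\phi'$ and $o=\phi_+-\phi_-$. Then $o$ is the indicator of the set where $h$ is odd. Since $\phi_++\phi_-=\phi+\phi'$, for any $A$ we have
\begin{equation}\label{mid}
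H_A(\phi)+H_A(\phi')-H_A(\phi_+)-H_A(\phi_-)=\tfrac14\big((h,Ah)-(o,Ao)\big).
\end{equation}
Also $|o|\le|h|$ and $|o(x)-o(y)|\le|h(x)-h(y)|$. Therefore
\begin{equation}\label{mid2}
\|o\|\le\|h\|,\qquad (o,Ko)\le(h,Kh).
\end{equation}

\subsection{response to a smooth shift}

\begin{lem}\label{response}
Let $A=K+m^2$ with $L^{-1}\le m\le1$. Suppose $|u|\le\frac12$ and $|Au|\le Cm^2$ pointwise, and let $\Gamma(a)=M_A(a+u)-M_A(a)$.
\begin{enumerate}
\item $|\Gamma_x(a)|\le C$ for all $x$ and $a$.
\item If $|u(x)|\ge\frac14$ then $\E\,\Gamma_x^2\ge c$.
\end{enumerate}
\end{lem}

\pr By (\ref{shift}), $M_A(a+u)-u$ is the mean on the substrate $a$ with the force $-Au$. The Gibbs measure satisfies the FKG lattice condition, so the mean is increasing in the force. For an integer $k$ the constant force $km^2$ changes the mean by exactly $k$. This proves the first part.

Let $g(s)$ and $\tilde g(s)$ be the values of $\log\langle e^{s\phi(x)}\rangle$ on the substrates $a$ and $a+u$. By (\ref{shift}),
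\[
g'(s)=M_{A,x}(a-sTA^{-1}\delta_x)+sTA^{-1}(x,x),
\]
and likewise for $\tilde g$. Thus $\E\int_{-1}^1(g'-\tilde g')^2ds=2\E\Gamma_x^2$. By (\ref{green}) the nonnegative quantities $g'(1)-g'(-1)$ and $\tilde g'(1)-\tilde g'(-1)$ have bounded means. So both are at most $C$ with probability at least $\frac12$.

It suffices to show that these bounds imply $\int_{-1}^1(g'-\tilde g')^2\ge c$ for any two probability measures on cosets of $\bbZ$ at distance at least $\frac14$. If not, take a sequence of pairs for which the integral tends to zero. Translate each pair so that $g'(0)=0$. Then $g$ is uniformly bounded on $[-1,1]$, and $\tilde g-g\to0$ uniformly there. Along a subsequence both measures and both cosets converge. The limits have the same Laplace transform on $(-1,1)$ but disjoint supports, a contradiction.

\section{Stability of the covariance}

\subsection{a preliminary lemma}

We write $D(\nu|\pi)$ for relative entropy. Call a probability measure $e^{-V}dx$ on $\bbR^d$ \emph{smooth} if $V$ is smooth and $\nabla^2V$ is bounded above and below by positive constants. We quote the following fact. If $X$ is smooth and centered with covariance $I$, there is a positive semidefinite matrix field $\tau$ such that for all smooth Lipschitz $f:\bbR^d\to\bbR^d$,
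\begin{equation}\label{stein}
\E\,(X,f(X))=\E\,\tr\big(\tau(X)\nabla f(X)\big),\qquad \E\|\tau(X)\|_{HS}^2\le2d .
\end{equation}
The kernel $\tau$ is the moment map Stein kernel of Fathi \cite{Fat19}, and the bound is due to Chen and Klartag \cite[Theorem 1.5 and Remark 4.1]{CK26}. See also \cite{Mil26}, where $\E\tau^2\le161\,I$ is proved for exactly this class of measures. Any universal constant would serve below. By a linear change of variables (\ref{stein}) also holds when the covariance is at most $I$.

The next lemma uses the transport formula for the entropy, as in \cite{CE17}. For $s,s'>0$ let $\delta(s,s')=\min(1,|\log(s/s')|)$. This is a metric.

\begin{lem}\label{transport}
Let $\pi,\nu$ be even log-concave probability densities on $\bbR^d$ with diagonal covariances $(s_i^2)$ and $(\tilde s_i^2)$. Then
\begin{equation}
\sum_i\delta(s_i,\tilde s_i)^2\le C\sqrt{d\,D(\nu|\pi)} .
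\end{equation}
\end{lem}

\pr Rescale the coordinates so that $s_i^2+\tilde s_i^2=1$. Then $\delta(s_i,\tilde s_i)\le C|s_i-\tilde s_i|$. So it suffices to prove $\sum_i(s_i-\tilde s_i)^2\le4\sqrt{dD}$ for the coordinate standard deviations of any two even log-concave measures with covariances less than $I$ and with $D=D(\nu|\pi)<\infty$.

We may assume both are smooth. Indeed convolution of both with a small Gaussian decreases $D$. Multiplying both by $e^{-\epsilon\|x\|^2}$ and normalizing then changes $D$ by $o(1)$ as $\epsilon\to0$. The covariances converge in both operations.

Let $R$ be the Brenier map from $\pi=e^{-V}dx$ to $\nu$. By Caffarelli's theorems \cite{Caf92}, \cite{Caf00} it is a smooth bi-Lipschitz map. Let $X\sim\pi$ and $Y=R(X)$, and let $l_i>0$ be the eigenvalues of $\nabla R(X)$. A change of variables, the convexity of $V$, and an integration by parts give
\[
D=\E\big[V(Y)-V(X)-\log\det\nabla R\big]\ge\E\sum_i(l_i-1-\log l_i).
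\]
Both $(1-l)_+^2$ and $(1-l^{-1})_+^2$ are at most $2(l-1-\log l)$. Since $\tau\ge0$,
\[
\E(X,X-Y)=\E\,\tr\big(\tau(I-\nabla R)\big)\le\E\,\|\tau\|_{HS}\|(I-\nabla R)_+\|_{HS}\le2\sqrt{dD}.
\]
The kernel of $\nu$ and the map $R^{-1}$ give the same bound for $\E(Y,Y-X)$. Add the two bounds and use $\E(X_i-Y_i)^2\ge(s_i-\tilde s_i)^2$.

\subsection{averaging at several temperatures}\label{average}

The relative entropy of the $A'$-state with respect to the $A$-state is $\cE(A',A)/T$. For long waves this is too large to use in lemma \ref{transport}, since their typical energy is much larger than $T$. We remedy this by giving each mode a temperature proportional to its energy.

\begin{lem}\label{stab}
Let $A,A'$ be admissible and let $I=-I$ be a set of momenta. Then
\begin{equation}
\sum_{p\in I}\hat A(p)\big|\sigma_A^2(p)-\sigma_{A'}^2(p)\big|
\le C\,\cE(A',A)^{1/8}\Big(\sum_{p\in I}\hat A(p)\big(\sigma_A^2(p)+\sigma_{A'}^2(p)\big)\Big)^{7/8}.
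\end{equation}
\end{lem}

\pr Let $x_p$ be the real Fourier coefficients of $\phi$ multiplied by $\hat A(p)^{1/2}$, so that $H_A=\frac12\sum_px_p^2$. Divide $I$ into nonempty classes $I_1,\dots,I_{\bar r}$ by the condition
\[
b_r\le\E_Ax_p^2+\E_{A'}x_p^2<2b_r,\qquad p\in I_r,
\]
where $b_1<\dots<b_{\bar r}$ are integer powers of $2$. Let $d_r=|I_r|$, $x^r=(x_p)_{p\in I_r}$, $\Sigma=\sum_rb_rd_r$, and $\cE=\cE(A',A)$. With a parameter $\mu>0$ put
\[
T_0=T,\qquad T_r=\max(T,\mu b_r),\qquad \mu_r=T_r/b_r .
\]
Then $T_r$ is nondecreasing in $r$.
\medskip

(1.) \emph{A reference measure.} Introduce fields $y^r\in\bbR^{I_r}$ and
\[
\tilde H(\phi,y)=H_A(\phi)+\tfrac12\sum_r\mu_r\|x^r-y^r\|^2 .
\]
For temperatures $t_r\ge T$ define
\begin{equation}
\begin{split}
F^0(a,y)&=-T\log\sum_{\phi\in a+\bbZ^\La}e^{-\tilde H(\phi,y)/T},\\
F^r(a,y^{>r})&=-t_r\log\Big[\Big(\frac{\mu_r}{2\pi t_r}\Big)^{d_r/2}\int e^{-F^{r-1}/t_r}\,dy^r\Big].
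\end{split}
\end{equation}
Completing the square shows that each $F^r$ is a positive definite quadratic form in $y^{>r}$ plus a smooth function with bounded derivatives. If all $t_r=T$ then $F^{\bar r}=F_A$.

Define a probability measure $\pi$ as follows. Choose $a$ uniformly. Then choose $y^{\bar r},\dots,y^1$ in turn, with conditional densities proportional to $e^{-F^{r-1}/t_r}$. Finally choose $\phi\in a+\bbZ^\La$ with weight $e^{-\tilde H/T}$.

When $t_r=T_r$ the law of $(\phi,y)$ under $\pi$ is log-concave. To see this let $G_r=\tilde H-F^r$, with $a=\phi$ modulo $\bbZ^\La$. The density is proportional to
\[
\exp\Big(-\sum_{r=0}^{\bar r}\big(T_r^{-1}-T_{r+1}^{-1}\big)G_r\Big),\qquad T_{\bar r+1}^{-1}=0 .
\]
So it suffices that each $G_r$ is convex. With $w$ ranging over $\bbR^{I_r}$ we have
\begin{align*}
e^{G_0/T}&=\sum_k\exp\Big(\big[\tilde H(\phi,y)-\tilde H(\phi+k,y)\big]/T\Big),\\
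e^{G_r/T_r}&=\mathrm{const}\int\exp\Big(\big[\tilde H(\phi,y)-\tilde H(\phi,y+w)+G_{r-1}(\phi,y+w)\big]/T_r\Big)dw .
\end{align*}
The differences of $\tilde H$ are affine in $(\phi,y)$, so convexity follows by induction. By Pr\'ekopa's theorem the law $\pi_r$ of $y^r$ is log-concave. It is also even and invariant under lattice translations, so its covariance is diagonal.
\medskip

(2.) \emph{Its free energy.} Fix $p\in I_r$ and add $-fy_p$ to $\tilde H$. This translates $x_p$ and $y_p$ and subtracts $\frac12f^2(1+\mu_r^{-1})$. Hence $-\partial_f^2\E F^{\bar r}=1+\mu_r^{-1}$, for any temperatures. On the other hand
\[
-\partial_f^2F^r=t_r^{-1}\Var_\pi(y_p|a,y^{>r}),
\]
and each later integration averages this and adds a nonnegative variance. Therefore $\E\,\Var_\pi(y_p|a,y^{>r})\le t_r(1+\mu_r^{-1})$.

Let $\mathsf h$ denote differential entropy. Since Gaussians maximize the entropy for given variances,
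\[
\frac{\partial}{\partial t_r}\E F^{\bar r}
=\frac{d_r}2\log\frac{2\pi et_r}{\mu_r}-\mathsf h_\pi(y^r|a,y^{>r})
\ge-\frac{d_r}2\log(1+\mu_r).
\]
Raise each $t_r$ from $T$ to $T_r$. If $T_r>T$ then $\mu_r=\mu$ and $T_r=\mu b_r$. So at $t_r=T_r$, which we assume from now on,
\begin{equation}\label{lowF}
\E F^{\bar r}\ge\E F_A-\tfrac12\mu^2\Sigma .
\end{equation}

(3.) \emph{Relative entropies.} Define $\nu$ by taking $(a,\phi)$ from the $A'$-model and letting $y^r$ be $x^r$ plus an independent centered Gaussian of covariance $b_rI$. Let $D_r$ be the $\nu$-averaged relative entropy of the law of $y^r$ given $(a,y^{>r})$, with respect to the same conditional law under $\pi$. Define $D_0$ in the same way for $\phi$ given $(a,y)$. Let $i_r\ge0$ be the mutual information under $\nu$ of $\phi$ and $y^r$ given $(a,y^{>r})$. Then
\[
\mathsf h_\nu(y^r|a,y^{>r})=\tfrac12d_r\log(2\pi eb_r)+i_r,\qquad
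S_\nu(\phi|a,y)=S_{A'}(\phi|a)-\sum_ri_r .
\]
It follows that
\begin{align*}
TD_0&=\E_\nu(\tilde H-F^0)-TS_{A'}(\phi|a)+T\sum_ri_r,\\
T_rD_r&=\E_\nu(F^{r-1}-F^r)-\tfrac12T_rd_r-T_ri_r .
\end{align*}
Add these identities. Use $\E_\nu\tilde H=\E_{A'}H_A+\frac12\sum_rT_rd_r$, together with $T_r\ge T$, $D_0\ge0$, and (\ref{lowF}). The result is
\[
\sum_{r\ge1}T_rD_r\le\cE+\tfrac12\mu^2\Sigma .
\]
Let $\nu_r'$ be the law of $y^r$ under $\nu$. By the chain rule $D(\nu'_r|\pi_r)\le\sum_{r'\ge r}D_{r'}$. Since $\sum_{r\le r'}b_r\le2b_{r'}\le2T_{r'}/\mu$ we obtain
\begin{equation}\label{entsum}
\sum_rb_rD(\nu_r'|\pi_r)\le2\mu^{-1}\cE+\mu\Sigma .
\end{equation}
The same bound holds for the laws $\nu_r$ built from the $A$-model, whose excess is zero.
\medskip

(4.) \emph{Conclusion.} Both $\nu_r$ and $\nu_r'$ are even and log-concave. Their covariances are diagonal, with entries $b_r+\E_Ax_p^2$ and $b_r+\E_{A'}x_p^2$ in $[b_r,3b_r]$. Compare each with $\pi_r$ by lemma \ref{transport}. The triangle and Schwarz inequalities give
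\[
\sum_{p\in I_r}\big|\E_Ax_p^2-\E_{A'}x_p^2\big|\le Cb_rd_r^{3/4}\big(D(\nu_r|\pi_r)+D(\nu'_r|\pi_r)\big)^{1/4}.
\]
By H\"older's inequality and (\ref{entsum}) the sum over $r$ is at most $C\Sigma^{3/4}(\cE/\mu+\mu\Sigma)^{1/4}$. Minimizing over $\mu$ completes the proof.

\subsection{momentum bands}

Fix an integer $n_*$ with $4^{n_*}\le L$. For $0\le n\le n_*$ let $A_n=K+4^{-n}$. For $0\le j<n_*$ let $\Pi_j$ be the projection on the band $2^{-j-1}<|p|/\pi\le2^{-j}$. Let $\Pi_{n_*}$ project on the remaining modes $|p|/\pi\le2^{-n_*}$. The rank of $\Pi_j$ is comparable to $N8^{-j}$, and on this band $\hat A_n$ is comparable to $4^{-\min(j,n)}$. Define
\[
v_j(A)=N^{-1}\E_A\|\Pi_j\phi\|^2 .
\]
Lemma \ref{stab} gives, for any admissible $A'$,
\begin{equation}\label{band}
|v_j(A_n)-v_j(A')|\le C\Big(4^{\min(j,n)}\,\frac{\cE(A',A_n)}N\Big)^{1/8}\big(v_j(A_n)+v_j(A')\big)^{7/8}.
\end{equation}

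\section{The main theorem}

\subsection{the theorem}

\begin{defn}
A scale $n$ with $n_*/2\le n<n_*$ is \emph{regular} if $v_j(A_n)\le(1+|j-n|)^{10}$ for all $0\le j\le n_*$.
\end{defn}

\begin{thm}\label{main}
There are $c_1>0$ and $n_1$, depending only on $T$ and $J$, such that $v_n(A_n)\ge c_1$ for every regular scale $n\ge n_1$.
\end{thm}

\rem The theorem turns an upper bound on the fluctuations into a lower bound. In section \ref{last} we show that if the total variance is a small multiple of $n_*$, then there is a regular scale at which $v_n(A_n)$ is small.

\subsection{proof of the theorem}

\subsubsection{preliminaries}

Write $m=2^{-n}$ and $A=A_n$, and drop the subscript on $H_A,F_A,M_A$. Let $\eta>0$ be a small number to be fixed at the end. The constants $C,c$ do not depend on $\eta$. Define
\begin{equation}
\eta_j=\eta\,2^{-|j-n|/200},\qquad \la_j=4^{-j}\eta_j^{15},\qquad t=\eta^{200}m,\qquad j_0=\lceil n/8\rceil .
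\end{equation}
In this section the index $i$ ranges over $0\le i\le n_*$ and the index $j$ over $j_0\le j\le n$. We take $n_1$ so large that $m\le\eta^{800}$. Since $\eta_j\ge\eta m^{1/200}$ and $N^{-1/2}\le m^3$, we then have
\begin{equation}\label{small}
t2^j=\eta_j^{200},\qquad 2^{-j}\le m^{1/8}\le\eta_j^{20},\qquad N^{-1/2}\le\la_j\eta_j^{100}.
\end{equation}

Let $P_j=\sum_{i\ge j}\Pi_i$. Its range contains the constants. Define
\[
Q_j(\phi)=N^{-1}\|(1-P_j)\phi\|^2,\qquad q_j=\E_AQ_j,\qquad A^{(j)}=A+\la_j(1-P_j),
\]
and
\[
Y_j(a)=\Big(q_j-\frac{2\big(F_{A^{(j)}}(a)-F(a)\big)}{\la_jN}\Big)_+ .
\]
The next lemma says that a weak mass on the short waves cannot reduce their norm by much.

\begin{lem}\label{sphere}
For $\eta$ sufficiently small, $\E Y_j\le2\eta_j^2$ and $\E_A(Q_j-q_j)_+\le3\eta_j^2$.
\end{lem}

\pr Let $\Delta=q_j-\E_{A^{(j)}}Q_j\ge0$. By (\ref{excess}), $\cE(A^{(j)},A)\le\la_jN\Delta$. Apply (\ref{band}) to the bands $i<j$ whose variance decreases. By regularity,
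\[
\Delta\le C\sum_{i<j}(4^i\la_j\Delta)^{1/8}v_i(A)^{7/8}\le C(\eta_j^{15}\Delta)^{1/8}(1+n-j)^{70/8}.
\]
Thus $\Delta\le C\eta_j^{15/7}(1+n-j)^{10}\le\eta_j^2$. By (\ref{concave}), $\E F_{A^{(j)}}-\E F\ge\frac12\la_jN(q_j-\eta_j^2)$. Now (\ref{varF}) and (\ref{small}) give the first bound.

For the second let $Z=\la_jN(q_j-Q_j)/2T$. By Jensen's inequality
\[
\langle Z_+\rangle\le\log(1+\langle e^Z\rangle)\le\log2+\la_jNY_j/2T .
\]
Hence $\E_A(q_j-Q_j)_+\le3\eta_j^2$. This equals $\E_A(Q_j-q_j)_+$, because $q_j$ is the mean of $Q_j$.

\subsubsection{a random force}

Let $\xi,\xi',\xi''$ be independent centered Gaussian fields of covariance $tI$, independent of $a$. Put $\zeta=A^{-1}\xi$ and $\zeta'=A^{-1}\xi'$. Then
\begin{equation}\label{zeta}
\E\|\Pi_i\zeta\|^2\le CNt\,8^{-i}16^{\min(i,n)}\le CN\eta_i^{200}.
\end{equation}
Let $G_\xi$ be the probability measure on $\chi\in a+\bbZ^\La$ with weight $\exp(-(H(\chi)+(\xi,\chi))/T)$. By (\ref{shift}), $\phi=\chi+\zeta$ has the Gibbs law on the substrate $a+\zeta$. So the mean of $\chi$ is $\bar\chi_\xi=M(a+\zeta)-\zeta$. Modulo $\bbZ^\La$ the substrate $a+\zeta$ is again uniform. Define
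\[
X=N^{-1/2}\|\bar\chi_{\xi'}-\bar\chi_\xi\| .
\]

\begin{lem}\label{tail}
For $\eta$ sufficiently small and every $\rho\ge1$,
\begin{equation}
\bbP\big(X>C\eta^{1/4}\rho^{3/4}\big)\le\bbP(X>\rho)+C\rho^{-1/4}.
\end{equation}
\end{lem}

The proof occupies the next three subsections. Throughout, $z=\rho^{1/4}$ and $\kappa_j=\rho^{3/2}\eta_j$.

\subsubsection{bounded fields}

Let $\psi=\bar\chi_{\xi''}$. Let $\cT$ be the set of $\chi\in a+\bbZ^\La$ such that for all $i,j$,
\begin{equation}\label{T}
\|\Pi_i\chi\|^2\le4Nz/\eta_i,\qquad Q_j(\chi)\le q_j+2z\eta_j,\qquad \|\chi-\psi\|\le2\rho\sqrt N/\eta .
\end{equation}
Partition the range of $P_j$ into congruent cubes of diameter $\sqrt{\eta_jN}$, with edges along the Fourier basis. A \emph{$j$-cell} is a nonempty set of the form $\{\chi\in\cT:P_j\chi\in\text{cube}\}$. The cells depend on $a$ and $\xi''$, but not on $\xi$ or $\xi'$.

Let $\cN_j$ be the number of cubes compatible with the first condition in (\ref{T}). The side $l$ of a cube satisfies $l^2\ge c\eta_j8^j$. In dimension at most $d$, a ball of radius $R$ meets at most $[C(1+R/(l\sqrt d))]^d$ cubes of side $l$. Apply this in each band, and use $\eta_i\ge2^{j-i}\eta_j$ for $i\ge j$. This gives
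\begin{equation}\label{count}
\log(2\cN_j)\le CN\sum_{i\ge j}8^{-i}\log\Big(2+\frac{8^{i-j}z}{\eta_i\eta_j}\Big)\le CN8^{-j}z/\eta_j .
\end{equation}
In particular, by (\ref{small}),
\begin{equation}\label{count2}
\log(2\cN_j/\eta_j^2)\le C\kappa_j\la_jN .
\end{equation}

For nonempty $\cS\subset a+\bbZ^\La$ we have
\begin{equation}\label{weight}
T\log G_\xi(\cS)=\Psi(\xi)-\Phi_\xi(\cS),
\end{equation}
where
\[
\Phi_\xi(\cS)=-T\log\sum_{\chi\in\cS}e^{-(H(\chi)+(\xi,\chi-\psi))/T},\qquad
\Psi(\xi)=F(a+\zeta)-H(\zeta)-(\xi,\psi).
\]
If $\cS\subset\cT$ then $\Phi_\xi(\cS)$ is Lipschitz in $\xi$ with constant $2\rho\sqrt N/\eta$.

We impose the following conditions on $(a,\xi,\xi',\xi'')$, for all $i$ and $j$.
\begin{enumerate}
\item[(a)] $\|\bar\chi_{\xi'}-\psi\|\le\rho\sqrt N$.
\item[(b)] $\|\xi\|^2\le ztN$, $\ \|\Pi_i\zeta\|^2\le z\eta_i^{10}N$, and $\int\|\chi-\bar\chi_\xi\|^2dG_\xi\le zN$. The same holds for $\xi'$.
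\item[(c)] With $G_{\xi'}$-probability at least $1-\eta$, the field $\phi=\chi+\zeta'$ satisfies all the bounds $\|\Pi_i\phi\|^2\le Nz/\eta_i$ and $Q_j(\phi)\le q_j+z\eta_j$.
\item[(d)] $Y_j(a+\zeta)\le z\eta_j$, $\ |F(a+\zeta\pm\sqrt\eta\,\mathbf 1)-F(a+\zeta)|\le z\sqrt N$, and $|\Psi(\xi)-\Psi(\xi')|\le z\sqrt N$.
\item[(e)] $|\Phi_\xi(\cC)-\Phi_{\xi'}(\cC)|\le\kappa_j\la_jN$ for every $j$-cell $\cC$.
\end{enumerate}

Condition (a) fails with probability $\bbP(X>\rho)$. We claim that each of the others fails with probability at most $C/z$, by Markov's inequality.

For (b) use (\ref{zeta}), (\ref{sumrule}), and (\ref{green}). For (c), regularity and lemma \ref{sphere} bound the averaged probability of a violation by
\[
z^{-1}\sum_iv_i(A)\eta_i+3z^{-1}\sum_j\eta_j\le C\eta/z .
\]
For (d) use lemma \ref{sphere}, (\ref{varF}), and the bounds
\[
\Var\,H(\zeta)\le t^2m^{-2}\tr A^{-1}\le CN,\qquad
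\E(\xi,\psi)^2=t\,\E\|\psi\|^2\le Cm\,n_*^{11}N\le CN .
\]
For (e) fix $a$ and $\xi''$. Gaussian concentration, (\ref{count}), and (\ref{small}) give
\[
\E\max_{\cC}|\Phi_\xi(\cC)-\Phi_{\xi'}(\cC)|\le C\frac\rho\eta\sqrt{tN\log(2\cN_j)}
\le CN\rho^{9/8}4^{-j}\eta_j^{98}\le C\frac{\eta_j}z\,\kappa_j\la_jN ,
\]
and $\sum_j\eta_j\le C$. This proves the claim.

From now on assume (a)--(e). If $\chi$ satisfies the first condition in (\ref{T}), then by (b)
\begin{equation}\label{Qshift}
|Q_j(\chi+\zeta)-Q_j(\chi)|\le\sum_{i<j}\big(4z\eta_i^{9/2}+z\eta_i^{10}\big)\le z\eta_j ,
\end{equation}
and likewise for $\zeta'$. So the fields in (c) satisfy the first two conditions in (\ref{T}). By (a) and (b) the third condition fails with $G_{\xi'}$-probability at most $z\eta^2/\rho^2$. Hence
\begin{equation}\label{Tbig}
G_{\xi'}(\cT)\ge1-2\eta .
\end{equation}

\subsubsection{a single step}

Fix $\theta$ with $\|\theta\|^2\le N$ and let $\ell(\chi)=(\theta,\chi)/N$. For nonempty $\cS$ choose a median $\med(\cS)$ of $\ell$ under $G_\xi(\cdot|\cS)$. Call $\cS$ \emph{$j$-likely} if
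\[
T\log G_\xi(\cS)\ge-C_0\kappa_j\la_jN .
\]
Here $C_0$ depends only on $T,J$ and is determined in the next subsection. For $j<n$ a $j$-likely set is also $(j+1)$-likely.

\begin{lem}\label{step}
Assume (a)--(e).
\begin{enumerate}
\item Let $\cA,\cB\subset\cT$ be $j$-likely, and suppose $\|P_j(\chi-\chi')\|^2\le4\eta_jN$ for all $\chi\in\cA$ and $\chi'\in\cB$. Then $|\med(\cA)-\med(\cB)|\le C\rho^{3/4}\eta_j^{1/4}$.
\item For any two $n$-likely sets, $|\med(\cA)-\med(\cB)|\le C\rho^{3/4}\eta^{1/4}$.
\end{enumerate}
\end{lem}

\pr Suppose $g=\med(\cA)-\med(\cB)>0$. Replace $\cA$ by its part where $\ell\ge\med(\cA)$, and $\cB$ by its part where $\ell\le\med(\cB)$. Each probability is at most halved, which only changes $C_0$. Translate both sets by $\zeta$, so that they lie in $b+\bbZ^\La$ with $b=a+\zeta$. For $\phi\in\cA$ and $\phi'\in\cB$ the difference $h=\phi-\phi'$ now satisfies $\|h\|^2\ge g^2N$.
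\medskip

(1.) Let $G^{(j)}$ be the Gibbs measure for $A^{(j)}$ on the substrate $b$. On both sets $Q_j\le q_j+3z\eta_j$ by (\ref{Qshift}). Together with $Y_j(b)\le z\eta_j$ this gives
\begin{equation}\label{both}
T\log\big(G^{(j)}(\cA)\,G^{(j)}(\cB)\big)\ge-C\kappa_j\la_jN .
\end{equation}
Let $\bar o=\|o\|^2/N$, which is also the spatial mean of $o$. The range of $P_j$ contains the constants, so $\|P_jo\|^2\ge\bar o^2N$. By (\ref{mid2}),
\[
(h,A^{(j)}h)-(o,A^{(j)}o)\ge\la_jN\Big(\frac{\|h\|^2}N-\bar o+\bar o^2-4\eta_j\Big)
\ge\la_jN\Big(\frac14\min(g^2,g^4)-4\eta_j\Big).
\]
For the last step consider separately the cases $\bar o\le\|h\|^2/2N$ and $\bar o>\|h\|^2/2N$. Now (\ref{mid}) and (\ref{PL}) yield
\[
T\log\big(G^{(j)}(\cA)\,G^{(j)}(\cB)\big)\le-\frac{\la_jN}4\Big(\frac14\min(g^2,g^4)-4\eta_j\Big).
\]
Comparing with (\ref{both}) we find $\min(g^2,g^4)\le C\kappa_j$, which gives the first bound.
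\medskip

(2.) Here we use the mass. Let $s=\sqrt\eta\le\frac14$. By (\ref{mid2}),
\[
\tfrac14\big((h,Ah)-(o,Ao)\big)+sm^2\sum_xo(x)\ge sm^2\|h\|^2\ge sm^2g^2N .
\]
Apply (\ref{PL}) with $f_3$ and $f_4$ the Boltzmann weights for the constant forces $-sm^2$ and $+sm^2$. Their sums are evaluated by (\ref{shift}). Writing $G$ for the Gibbs measure on $b$, we get
\[
T\log\big(G(\cA)G(\cB)\big)+sm^2g^2N\le s^2m^2N+2F(b)-F(b+s\mathbf 1)-F(b-s\mathbf 1).
\]
By (d) and (\ref{small}) this implies $sg^2\le C\rho^{3/2}\eta$, which is the second bound.

\subsubsection{lowering the cutoff}

We now finish the proof of lemma \ref{tail}. Choose $\theta$ so that $\ell(\bar\chi_{\xi'})-\ell(\bar\chi_\xi)=X$. This is allowed since lemma \ref{step} holds for all $\theta$ at once. Choose quantiles $\alpha,\alpha'$ with
\[
G_{\xi'}(\ell>\alpha')\le3\eta\le G_{\xi'}(\ell\ge\alpha'),\qquad
G_\xi(\ell<\alpha)\le3\eta\le G_\xi(\ell\le\alpha).
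\]
By (b) the variance of $\ell$ is at most $z$ in both measures. The one-sided Chebyshev inequality gives
\begin{equation}\label{quant}
X\le\alpha'-\alpha+C\sqrt{\eta z}.
\end{equation}

Call a $j$-cell \emph{heavy} if its $G_{\xi'}$-probability is at least $\eta_j^2/\cN_j$. By (\ref{weight}), (\ref{count2}), (d), and (e), a heavy $j$-cell is $j$-likely if $C_0$ is large enough. The cells that are not heavy, at all levels together, have $G_{\xi'}$-probability at most $\sum_j\eta_j^2\le\eta/2$.

Consider the fields in $\cT$ which have $\ell\ge\alpha'$ and whose cells are all heavy. By (\ref{Tbig}) they have $G_{\xi'}$-probability at least $\eta/2$. So there is a set $\cS$ of such fields, contained in a single $j_0$-cell, with $G_{\xi'}(\cS)\ge\eta/(2\cN_{j_0})$. The Lipschitz bound and (b) give
\[
|\Phi_\xi(\cS)-\Phi_{\xi'}(\cS)|\le4N\rho^{9/8}m^{1/2}\le C\kappa_{j_0}\la_{j_0}N .
\]
In the last step we used $m^{1/4}\le4^{1-j_0}$ and $m^{1/4}\le\eta_{j_0}^{40}$. Hence $\cS$ is $j_0$-likely for $C_0$ large enough. The set $\{\ell\le\alpha\}$ is $n$-likely by (\ref{small}).

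Pick $\chi_*\in\cS$ and let $\cC_j$ be its $j$-cell. Consider the sequence of sets
\[
\cS,\quad \cC_{j_0},\quad \cC_{j_0+1},\quad\dots,\quad \cC_n,\quad \{\ell\le\alpha\}.
\]
The first part of lemma \ref{step} applies to the first pair at level $j_0$. It applies to $\cC_j,\cC_{j+1}$ at level $j+1$, because $\|P_{j+1}(\chi-\chi_*)\|^2\le\eta_{j+1}N$ on both sets. The second part applies to the last pair. The first median is at least $\alpha'$ and the last is at most $\alpha$. Therefore
\[
\alpha'-\alpha\le C\rho^{3/4}\sum_j\eta_j^{1/4}\le C\rho^{3/4}\eta^{1/4}.
\]
With (\ref{quant}) this shows that (a)--(e) imply $X\le C\eta^{1/4}\rho^{3/4}$. Lemma \ref{tail} is proved.

\subsubsection{completion of the proof}

For small $\eta$, lemma \ref{tail} implies $\bbP(X>\rho)\le\bbP(X>\rho^{4/3})+C\rho^{-1/3}$. Since $X$ is finite, iteration gives $\bbP(X>\rho)\le C\rho^{-1/3}$ for $\rho\ge2$. Use the lemma once more with $\rho=\eta^{-1/4}$ to get $\bbP(X>C\eta^{1/16})\le C\eta^{1/16}$. Together with (\ref{zeta}) this yields
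\begin{equation}\label{nochaos}
\E\min\Big(1,\,N^{-1}\|M(a+\zeta)-M(a+\zeta')\|^2\Big)\le C\eta^{1/16}.
\end{equation}

Let $p$ be a momentum in band $n$. Put $u(x)=\frac12\cos(p\cdot x)$ and $\Gamma(a)=M(a+u)-M(a)$. The spatial mean of $\cos^2(p\cdot x)$ is $\frac12$, so $|u|\ge\frac14$ on at least a third of the sites. By lemma \ref{response}, $\Gamma$ is bounded and $\E\|\Gamma\|^2\ge cN$. The boundedness and (\ref{nochaos}), applied at $a$ and at $a+u$, give
\begin{equation}\label{nochaos2}
\E\|\Gamma(a+\zeta)-\Gamma(a+\zeta')\|^2\le C\eta^{1/16}N .
\end{equation}

Expand $F(a)=\sum_{k\in\bbZ^\La}F_ke^{2\pi i(k,a)}$. Since $M=A^{-1}\nabla F$, the Fourier coefficients of $\Gamma$ are
\[
\hat\Gamma_k=2\pi i\,F_k\big(e^{2\pi i(k,u)}-1\big)A^{-1}k .
\]
The left side of (\ref{nochaos2}) equals
\[
2\sum_k\|\hat\Gamma_k\|^2\big(1-e^{-4\pi^2t\|A^{-1}k\|^2}\big).
\]
So the terms with $t\|A^{-1}k\|^2\ge1$ contribute at most $C\eta^{1/16}N$ to $\E\|\Gamma\|^2$. The remaining terms contribute at most
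\[
\frac Ct\sum_k|F_k|^2(k,u)^2\le\frac Ct\,\E(u,\nabla F)^2
=\frac Ct\,\hat A(p)^2\,\E(u,M)^2\le\frac Ct\,m^4\sigma_A^2(p)N .
\]
Since $t=\eta^{200}m$ we arrive at
\[
c\le C\eta^{1/16}+C\eta^{-200}m^3\sigma_A^2(p).
\]
Fix $\eta$ so small that the first term on the right is at most $c/2$. This also fixes $n_1$. Then $m^3\sigma_A^2(p)$ is bounded below by a positive constant depending only on $T$ and $J$. Band $n$ contains at least $cNm^3$ modes, so theorem \ref{main} follows.

\section{Removing the mass}\label{last}

Let $V_n=\E_{A_n}\phi(0)^2=\sum_jv_j(A_n)$.

\begin{lem}\label{massive}
If $n_*\ge2n_1+4$ and $4^{n_*}\le L$, then $V_{n_*}\ge cn_*$.
\end{lem}

\pr Write $V_{n_*}=\epsilon n_*$. For $n<n_*$ let $\Delta_n=V_{n+1}-V_n$, and let $\Delta_{n_*}=0$. By (\ref{concave}) and (\ref{excess}) we have $\Delta_n\ge0$ and $\cE(A_n,A_{n+1})\le4^{-n}N\Delta_n$. Combine (\ref{band}) with the inequality $|s^{1/8}-s'^{1/8}|\le|s-s'|/\max(s,s')^{7/8}$. This gives
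\begin{equation}\label{flow}
\big|v_j(A_{n+1})^{1/8}-v_j(A_n)^{1/8}\big|\le C\big(4^{-(n-j)_+}\Delta_n\big)^{1/8}.
\end{equation}

Let $\omega_j=\Delta_j+v_j(A_{n_*})$, so that $\sum_j\omega_j\le2\epsilon n_*$. The average of $\sum_j\omega_j(1+|j-n|)^{-2}$ over $n_*/2\le n<n_*$ is at most $C\epsilon$. Hence there is an $n$ in this range with $\omega_j\le C\epsilon(1+|j-n|)^2$ for all $j$. For this $n$, summing (\ref{flow}) gives
\[
v_j(A_n)^{1/8}\le\omega_j^{1/8}+C\sum_{i=n}^{n_*-1}\big(4^{-(i-j)_+}\omega_i\big)^{1/8}
\le C\epsilon^{1/8}(1+|j-n|)^{5/4}.
\]
Thus $v_j(A_n)\le C\epsilon(1+|j-n|)^{10}$. If $C\epsilon<\min(1,c_1)$, then $n$ is regular and $v_n(A_n)<c_1$. This contradicts theorem \ref{main}, so $\epsilon\ge c$.
\bigskip

We return to the massless model of the introduction.

\begin{thm}\label{final}
For every $0<T<\infty$ there is $c>0$, depending only on $T$ and $J$, such that for all $L$ and all integers $1\le r<L/2$,
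\begin{equation}
\bar B(r)\ge c\log r .
\end{equation}
\end{thm}

\pr For $x\ne0$ the difference $\phi(x)-\phi(0)$ is uniform modulo $1$, so $B(x)\ge\frac1{12}$. It therefore suffices to show that $b=1+\bar B(r)$ is at least $c\log r$ for large $r$.

The law of the differences is translation invariant, so $\sqrt B$ is subadditive. For $|x|\le r$, average the inequality $B(x)\le2B(y)+2B(x-y)$ over the $y$ with $|y|\le r$ and $|x-y|\le r$. This gives $B(x)\le32\bar B(r)$. Consequently for all $x$,
\begin{equation}\label{Bx}
B(x)\le Cb\,(1+|x|/r)^2 .
\end{equation}

Let $n_*$ be the largest integer with $16^{n_*}\le r$, and now let $m=2^{-n_*}$, so that $m^2\ge r^{-1/2}$. Let $F_K$ be the free energy of the massless model with $\phi(0)=a(0)$. Summing over constant integer shifts of $\phi$, and using $m^2N\ge1$, we find $F_{K+m^2/4}\ge F_K-C$. Then (\ref{concave}) gives
\begin{equation}\label{lower}
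\E F_{K+m^2}-\E F_K\ge\tfrac38m^2NV_{n_*}-C .
\end{equation}

For an upper bound we construct a trial state. Partition $\La$ into boxes with sides between $r$ and $2r$. Mark one site in each box, the origin being one of the marked sites. Sample $\phi$ from the massless model. On each box let $k$ be the integer part of $\phi$ at the marked site. The trial field is $\phi-k\in a+\bbZ^\La$.

The sites $x$ and $x+w$ lie in different boxes for a fraction at most $C\min(1,|w|/r)$ of the sites $x$. Together with (\ref{Bx}) this gives
\[
\E\|\phi-k\|^2\le CbN,\qquad \E(\phi,K\phi)\le CbN,\qquad \E(k,Kk)\le CbN/r .
\]
By the Schwarz inequality,
\[
\E H_{K+m^2}(\phi-k)\le\tfrac12\E(\phi,K\phi)+CbN(m^2+r^{-1/2}).
\]
Since $k(0)=0$, the field $k$ is determined by its increments along a spanning tree of adjacent boxes. Each increment is an integer with second moment at most $Cb$. So $k$ has entropy at most $CbN/r^3$, and
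\[
S(\phi-k|a)\ge S(\phi|a)-CbN/r^3 .
\]
The Gibbs variational principle now gives $\E F_{K+m^2}-\E F_K\le Cbm^2N$. Comparing with (\ref{lower}) we get $V_{n_*}\le Cb$. By lemma \ref{massive}, $b\ge cn_*\ge c\log r$. This completes the proof.
\bigskip

The generality allowed in $K$ also covers a smooth pinning potential of arbitrary strength.

\begin{cor}
Let $\gamma>0$. Consider real fields $\vartheta$, modulo constant integer shifts, with the weight
\begin{equation}
\exp\Big(-\frac{(\vartheta,-\Delta\vartheta)}{2T}\Big)\prod_{x\in\La}\ \sum_{k\in\bbZ}\exp\Big(-\frac{\gamma\,(\vartheta(x)-a(x)-k)^2}{2T}\Big).
\end{equation}
This is the vortex-free random field XY model with a Villain field term. The bound of theorem \ref{final} holds for $\vartheta$, with $c$ depending on $T$ and $\gamma$.
\end{cor}

\pr Regard $\phi=a+k$ as a second field and integrate out $\vartheta$. The result is our model with $K=\gamma-\gamma^2(\gamma-\Delta)^{-1}$. Here $J(w)=\gamma^2(\gamma-\Delta)^{-1}(0,w)$, computed on $\bbZ^3$, is positive and decays exponentially.

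Given $\phi$, the field $\vartheta$ is Gaussian with mean $\gamma(\gamma-\Delta)^{-1}\phi$. So the variance of each nonzero Fourier mode of $\vartheta$ is at least $\gamma^2/(\gamma+12)^2$ times that of $\phi$. Since $B(x)$ is a combination of these variances with nonnegative coefficients, the result follows.
\bigskip

\rems The estimate concerns the average of $B(x)$ over $|x|\le r$, and the constant is not explicit. We have not proved a matching upper bound or the existence of an amplitude. The Villain form of the potential is used for log-concavity, and the proof does not cover the cosine potential. Lemma \ref{stab} makes no use of the dimension or of the sign of the couplings. For a medium with several coupled displacement components the main missing ingredient is a substitute for (\ref{mid2}).

\end{document}
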